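\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
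\newcommand{\sN}{\mathsf{N}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}

\title[Twisted commutative algebras are noetherian]{Twisted commutative algebras are noetherian\\ in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The upwards half of the Brauer category is governed by a twisted commutative algebra, and the known proof that the Brauer category is noetherian goes through this algebra. Whether all finitely generated twisted commutative algebras in characteristic zero are noetherian has been a basic open problem. We prove that they are. It follows that the equations and syzygies of any functorial family of varieties of tensors are generated in bounded degree. The proof has two ingredients: resolution of singularities for morphisms of infinite dimensional $\GL$-superschemes, and a vanishing theorem proved with operators on Fock space.
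\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}

Let $V$ be a vector space over a field of characteristic~0. By Hilbert's basis theorem, every ideal of $\Sym(\Sym^d V)$ is finitely generated when $V$ is finite dimensional. Suppose that we have such an ideal for every $V$, depending functorially on $V$. Can the degrees of the generators be bounded independently of $V$?

The natural setting for this question is that of \defi{twisted commutative algebras} (tca's), the commutative algebras in the tensor category of linear species. By Schur--Weyl duality, these are also the commutative algebras in the category of polynomial functors \cite{expos}. A tca, or a module over one, is \defi{finitely generated} if it is generated by a subfunctor of finite length. A tca is \defi{noetherian} if all submodules of finitely generated modules are finitely generated.

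\begin{theorem} \label{thm:main}
Every finitely generated twisted commutative algebra over a field of characteristic~$0$ is noetherian.
\end{theorem}

\subsection{Uses}

The theorem implies that finitely generated modules have resolutions by finitely generated free modules. Evaluating such a resolution on $V$ gives the following.

\begin{corollary}
Let $F$ be a polynomial functor of finite length, and let $I$ be a homogeneous ideal of $\Sym(F)$. For each $q \ge 0$, the $q$th syzygies of $I(V)$ are generated in degrees bounded independently of $V$.
\end{corollary}

This applies, for example, to the ideal of tensors of order $d$ and slice rank at most $r$, and to the ideal of forms of degree $d$ and strength at most $r$, for all $d$ and $r$.

Sam and Snowden \cite{brauercat2} describe modules over many diagram categories as representations of curried Lie algebras in linear species. For the Brauer category and its signed and spin variants, the raising operators form an honest Lie algebra of finite length. The next corollary treats all Lie algebras of this kind.

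\begin{corollary}
Finitely generated modules over a Lie algebra of finite length in linear species are noetherian. In particular, for every $d$, finitely generated modules are noetherian over the category of finite sets whose morphisms are injections together with a partition of the complement of the image into blocks of size $d$.
\end{corollary}

\begin{proof}
The enveloping algebra of $\mathfrak{n}$ has a filtration whose associated graded algebra is a quotient of $\Sym(\mathfrak{n})$. The second statement is the case of the abelian Lie algebra $\Sym^d$.
\end{proof}

For $d=1$ this category is $\mathbf{FI}$, and for $d=2$ it is the upwards Brauer category.

\subsection{Method}

Let $P=\Sym(F)$. We must show that $\Tor_1^P(M,\bC)$ vanishes in large degrees for every finitely generated graded module $M$. We argue by noetherian induction on the support $X$ of $M$. There are three steps.
\begin{enumerate}
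\item We prove a vanishing theorem of Serre type for smooth projective spaces of tensors, and for towers of them in which each map is smooth up to finite dimensional singularities. The classical proof descends from the top cohomological degree, and there is no such degree here. We replace it by a spectral estimate that does not depend on $\dim V$.
\item We construct resolutions of singularities, both of spaces and of morphisms. The usual invariant of weighted resolution need not be well-ordered in infinite dimensions, so we use one that gives priority to coordinates of high polynomial degree.
\item We resolve $X$, and move from the pullback of $\mathcal{O}(n)$ to an ample class by subtracting exceptional divisors. The error terms live on divisors lying over smaller closed subsets of $X$, and the maps to these subsets can be very singular. We therefore prove, by the same induction, a statement about \emph{all} smooth spaces over $X$ (Theorem~\ref{thm:acyclic}). The point is that such a space can be traded for a model to which (a) applies, at the cost of poles along a still smaller subset.
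\end{enumerate}

\subsection{Open problems}

The proof is not effective. Can one bound the degrees of the equations for strength or slice rank explicitly? It would also be interesting to treat algebras with odd generators, and to use Theorem~\ref{thm:main} to study Hilbert series and Grothendieck groups of general tca's.

\subsection{Relation to previous work}

Theorem~\ref{thm:main} was known for tca's generated in degree one, and more generally for bounded tca's \cite{delta,expos}. It was proved for $\Sym(\Sym^2 V)$ and $\Sym(\bigwedge^2 V)$ by Nagpal, Sam, and Snowden \cite{NSS}, and for these algebras with one copy of $V$ adjoined by Sam and Snowden \cite{sp}; see \cite{DL} for a recent account. Noetherianity of the Brauer category is deduced from \cite{NSS} in \cite{brauercat1}. Ganapathy \cite{Ga} showed that the analogous statement for $\GL$-algebras fails in characteristic two. Draisma \cite{Dr} proved the topological version of the theorem, and Snowden \cite{spec} extended it to all equivariant primes by using super vector spaces. We rely on both results. The local structure of $\GL$-varieties is studied in \cite{BDES,CDS}.

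Our resolution algorithm adapts the weighted centers of Abramovich--Temkin--W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}, in the form given by W{\l}odarczyk \cite{Wl}. In finite dimensions, resolution of morphisms is carried out in \cite{ATWrel}, and centers that give priority to some coordinates appear in \cite{ABTW}. The vanishing theorem is modeled on the Bochner--Kodaira method. Asymptotically commuting operators on spaces of polynomials also underlie work on the Arveson--Douglas conjecture \cite{EE,BD}, which concerns finitely many variables and is not used here.

\subsection{Notation and conventions}

We work over $\bC$ until the last paragraph of the paper. An \defi{algebra} is a finitely generated tca, regarded as a polynomial functor, with an additional grading by a lattice; we call this grading the \defi{multidegree}. Ideals and modules are equivariant and homogeneous. An algebra is a \defi{domain} if it is non-zero and a product of non-zero ideals is non-zero, and primes are defined accordingly. An algebra is \defi{ordinary} if it is a constant functor. A \defi{free} $R$-module is one of the form $R \otimes X$.

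It is convenient to fix an ultrapower of $\bR$. Thus a non-standard number or multidegree is a sequence, and an assertion about it is to hold for almost all terms. We write $a \ll b$ if $a/b$ is infinitesimal. We use overspill: an assertion that holds for all infinitesimal values of some parameters holds for all sufficiently small standard values.

\subsection{Outline}

We set up local geometry in \S \ref{s:local} and towers in \S \ref{s:tower}. Canonical centers are constructed in \S \ref{s:center}, and used in \S \ref{s:res} to resolve singularities. The vanishing theorem is proved in \S \ref{s:van}, which is independent of \S \ref{s:center} and \S \ref{s:res}. We prove Theorem~\ref{thm:main} in \S \ref{s:main}.

\section{Local geometry} \label{s:local}

\subsection{Points, charts, and stalks}

Polynomial functors can be evaluated on super vector spaces. From now on $V=\bC^{\infty|\infty}$, and $W$ denotes a space $\bC^{a|a}$ with $a$ finite. Subfunctors of a polynomial functor $X$ correspond to $\mathfrak{gl}(V)$-stable subspaces of $X(V)$; see \cite[\S 2.1]{spec}.

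A \defi{point} of an algebra $R$ is a homomorphism $R(W) \to \bC$. We identify it with its composite with the projection $R(W') \to R(W)$ when $W \subset W'$. For an even element $h \in R(W)$, let $D(h)$ be the set of points at which some translate of $h$ under $\GL_\infty \times \GL_\infty$ is non-zero. An \defi{open set} is a union of such sets. We write $Z(I)$ for the zero set of an ideal $I$. We use the following results.
\begin{itemize}
\item[(F1)] Any union of sets $D(h)$ is a finite union. This is Draisma's theorem \cite{Dr}, applied to the quotient of $R(\bC^\infty \otimes \bC^{1|1})$ by its odd elements.
\item[(F2)] If $I$ is finitely generated and $Z(J) \subset Z(I)$, then $J$ contains a power of $I$. The sets $Z(I)$ satisfy the descending chain condition, and each is a finite union of zero sets of primes. Any two non-empty open sets of a domain meet. See \cite[\S 1.3]{spec}.
\end{itemize}
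In particular, an ideal of a domain that vanishes on a non-empty open set is zero.

Given $W$, put $\Sh M=M(W \oplus V)$. This is graded by \defi{$V$-degree}. If $M$ is finitely generated, each graded piece has finitely generated multiplicity modules over the noetherian superalgebra $R(W)$. A \defi{chart} is a ring $S=(\Sh R)[1/h]$ with $h \in R(W)$ even. The \defi{stalk} $M_p$ at a point $p$ of $R(W)$ is obtained from $\Sh M$ by tensoring with the completion of $R(W)$ at $p$. Charts and stalks are polynomial functors of $V$ with values in super vector spaces, and all constructions on them are $\GL(V)$-equivariant. The definitions above apply to charts as well.

\begin{itemize}
\item[(F3)] If $M$ and $\fb$ are finitely generated and $M_p=0$ for all $p \notin Z(\fb)$, then a power of $\fb$ kills $M$.
\end{itemize}
Indeed, any even $h \in \fb(W)$ has a power that kills the generators of $M(V)$, and this power lies in the annihilator of $M$. Now apply (F2).

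We say that a property holds \defi{on} an open set if it holds for all stalks there.

\begin{lemma} \label{lem:glue}
Let $U$ be an open set.
\begin{enumerate}
\item Let $N$ be a subquotient of a finitely generated module whose stalks on $U$ are generated in $V$-degrees at most $b$. Then $N$ agrees on $U$ with a finitely generated submodule.
\item Suppose that we are given ideals on charts whose translates cover $U$, that these ideals and their translates agree on overlaps, and that they are stable under $\mathfrak{gl}(W \oplus V)$ and the Euler derivations of the multigrading. Then they are induced by an ideal of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), write $U=\bigcup D(h_i)$, with finitely many $h_i$ in a single $R(W)$. For (a), take the submodule generated by the part of $\Sh N$ of $V$-degree at most $b$. For (b), let $K_i \subset \Sh R$ be the preimage of the ideal on the $i$th chart. It comes from an ideal of $R$. Every element of $K_i$ is carried into $K_j$ by a power of $h_i$, so $\bigcap_j K_j$ induces the given ideals.
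\end{proof}

\subsection{Smoothness}

Let $G$ be a finite length polynomial functor of $V$ with values in super vector spaces. We write $B_p[[G]]$ for the ring of power series in the part of $G$ of $V$-degree~0, and polynomials in the rest. A map $B \to R$ is \defi{smooth} at $p$ if $R_p=B_p[[G]]$, where $B_p$ is the stalk at the image of $p$. We then call $G \subset R_p$ a system of \defi{coordinates}. Its \defi{dimension} is the total dimension of $G(\bC^{m-a|m-a})$, as a polynomial in $m$; this does not depend on $W=\bC^{a|a}$.

Suppose that $B \to R$ is smooth on a neighborhood of $p$. Coordinates at $p$ may be chosen in $\Sh R$. On a small enough chart $S$ they remain coordinates at every point, after subtracting constants: this only concerns the module of differentials in the finitely many $V$-degrees in which $R$ has generators. Partial derivatives are then defined on $S$, and $S$ is a polynomial ring in the coordinates of positive $V$-degree.

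The following definition describes the singularities that we will tolerate.

\begin{definition}
A chain $L_0 \to \cdots \to L_r$ of quotients of rings $\bC[[G]]$ is \defi{mild} if there are compatible surjections $Q_i=\bC[[G_0 \oplus \cdots \oplus G_i]] \to L_i$ and a number $c$ such that $\Tor^{Q_i}_q(L_i,\bC)$ has $V$-degree~0 for all $q$, and vanishes for $q \ge c$. For a family of chains, we require that one $c$ works for all of them.
\end{definition}

The stalks of a chain of ordinary algebras are mild, by Hilbert's syzygy theorem.

\begin{lemma} \label{lem:mild}
Let $B_\bullet \to L_\bullet$ be a map of chains with each $B_i \to L_i$ flat. If $B_\bullet$ and the chain $\overline{L}_\bullet$ of closed fibers are mild, then so is $L_\bullet$.
\end{lemma}

\begin{proof}
Let $Q_i \to B_i$ and $\overline{Q}_i \to \overline{L}_i$ be as in the definition, and present $L_i$ using the variables of both. By flatness, $\Tor^{Q_i}(L_i,\bC)=\overline{L}_i \otimes \Tor^{Q_i}(B_i,\bC)$. Now use the change of rings spectral sequence.
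\end{proof}

\section{Towers} \label{s:tower}

A tower is a sequence of projective morphisms, described by multigraded coordinate rings.

\subsection{Definitions}

For a point $p$ of $R$, let $c(p)$ be the cone spanned by the multidegrees of the homogeneous functions that are non-zero at $p$. Choose finitely many homogeneous subfunctors generating $R$, and call them \defi{blocks}. Then $c(p)$ is spanned by the multidegrees of the blocks that are non-zero at $p$. Thus only finitely many cones occur, and they are rational polyhedral.

\begin{definition}
A \defi{tower} is a chain of algebras $\bC=R_{-1} \to R_0 \to \cdots \to R_r$, with $R_i$ graded by $\Lambda_0 \oplus \cdots \oplus \Lambda_i$, together with non-zero \defi{directions} $\omega_i \in \Lambda_i \otimes \bR$, subject to two conditions.
\begin{enumerate}
\item The part of $R_i$ whose multidegree has $\Lambda_i$-component zero is the image of $R_{i-1}$.
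\item Inductively, let $U_i$ be the open set of points $p$ of $R_i$ that lie over $U_{i-1}$ and are such that $\omega_i$ belongs to the projection of $c(p)$ to $\Lambda_i \otimes \bR$. Then for $p \in U_i$ it belongs to the interior of this projection.
\end{enumerate}
We put $U=U_r$. A non-standard multidegree $\chi=(\chi_0,\ldots,\chi_r)$ is \defi{admissible} if $|\chi_0| \gg \cdots \gg |\chi_r| \gg 1$ and the ray through $\chi_i$ is infinitely close to the ray through $\omega_i$ for all $i$.
\end{definition}

\begin{lemma} \label{lem:cone}
Let $\chi$ be admissible. Then $\chi \in c(p)$ if and only if $p \in U$. If a finitely generated $R_r$-module $M$ vanishes on $U$, then $M_\chi=0$.
\end{lemma}

\begin{proof}
The vectors in $c(p)$ with last component zero form the cone of the image of $p$ in $R_{r-1}$. If $p \in U$, subtract from $\chi$ a vector of $c(p)$ of size $O(|\chi_r|)$ with last component $\chi_r$, and use induction on $r$. Conversely, suppose $\chi \in c(p)$. Then $\omega_r$ is in the projection of $c(p)$. Since $c(p)$ is polyhedral, it contains a vector with last component zero within $O(|\chi_r|)$ of $\chi$, and induction applies again.

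If a set of blocks is not simultaneously non-zero at any point of the support of $M$, then its product acts nilpotently on $M$, by (F3). The multidegrees of $M$ are therefore within bounded distance of the cones $c(p)$ with $p$ in the support. This gives the second statement.
\end{proof}

Thus if $J \subset R_i$ is finitely generated and $JM$ vanishes on $U$, we can divide $M$ and the algebras $R_i, \ldots, R_r$ by $J$ without changing $M$ in admissible multidegrees. We call this \defi{trimming}, and do it freely. The lemma also shows that the first two levels of a tower can be \defi{merged} into one, with direction $(\omega_0,\epsilon \omega_1)$ for small $\epsilon>0$, without changing $U$.

\begin{definition}
A tower is \defi{regular from level $e$} if there are ordinary algebras $O_e \to \cdots \to O_r$, with compatible maps $O_i \to R_i$, such that:
\begin{enumerate}
\item $R_e$ is smooth over $O_e$ on $U_e$;
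\item $R_e \otimes_{O_e} O_i \to R_i$ is flat on $U_i$ for all $i \ge e$;
\item at the points of $U$, the closed fibers of the maps in (b) form a mild family of chains.
\end{enumerate}
\end{definition}

In this case the stalks of $R_e \to \cdots \to R_r$ are mild on $U$, by Lemma~\ref{lem:mild}.

\subsection{Blow-ups} \label{ss:blow}

Let $\cF$ be the multiplicative filtration of an algebra $R$ generated by finitely many finitely generated ideals $\fa_\nu$, placed in positive integer orders $j_\nu$. Its \defi{blow-up} is
\[
R'=R[s,\fa_\nu s^{-j_\nu}] \subset R[s^{\pm 1}].
\]
We add a copy of $\bZ$ to the lattice, and give $s$ multidegree $(0,-1)$. An open set $U$ of $R$ determines the open set $U'$ of points over $U$ at which some $\fa_\nu s^{-j_\nu}$ is non-zero. On $U'$, the blow-up depends only on the restriction of $\cF$ to $U$. A module $M$ determines the module $M'=\bigoplus_j (\cF^j M)s^{-j}$.

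To blow up a tower at level $i$, we take a filtration of $R_i$ and blow up $R_i,\ldots,R_r$. With the direction $(\omega_i,\epsilon)$, for small $\epsilon>0$, the result is a tower whose open sets are the sets $U'_l$ just defined. Indeed, at a point of $U'_i$, the projected cone contains a neighborhood of $\omega_i$ in $\Lambda_i \otimes \bR$ and a vector with positive last entry. Conversely, if the projected cone contains $(\omega_i,\epsilon)$ for arbitrarily small $\epsilon$, then it contains such a vector and $(\omega_i,0)$. We also allow this construction to start from a dummy level, with $R_i=R_{i-1}$ and $\Lambda_i=0$.

\section{Canonical centers} \label{s:center}

\subsection{The invariant}

Let $B \to R$ be smooth on an open set $U$, with coordinates of $V$-degree at most $d$. In this section we allow $B$ and $R$ to be charts. A \defi{marked ideal} $I$ is a family of ideals $I_j$, not necessarily finitely generated, indexed by finitely many positive rational numbers. An ideal is regarded as a marked ideal with $j=1$.

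A system of coordinates $x$ is \defi{weighted} if it is decomposed into subfunctors $x^w$, indexed by rational numbers $w \ge 0$. A \defi{center} for $I$ at $p$ is a multiplicative filtration $(\cF^\lambda)$ of $R_p$ with the following properties: it is generated by a filtration of $B_p$ and by weighted coordinates, with $x^w$ in order $w$; the ideals $\cF^\lambda$ are proper for $\lambda>0$; and $I_j \subset \cF^j$ for all $j$. Its \defi{base part} is the filtration $\fc^\lambda=\cF^\lambda \cap B_p$.

For $w>0$, let $\mu(e,w)$ be the coefficient of $m^e$ in the dimension of $x^w$. We call the function $\mu$ the \defi{invariant} $\inv(x)$. We compare two invariants at the lexicographically largest pair $(e,w)$ at which they differ. Small invariants correspond to bad singularities.

\begin{proposition} \label{prop:center}
Suppose that $I$ vanishes at $p \in U$. There are a chart $S$ at $p$ and weighted coordinates $x$ on $S$ with the following properties. Let $\cF$ be generated by $x$ and by the derivatives $\partial^\alpha f$ of the elements $f \in I_j$, placed in order $j-\alpha \cdot w$. Then $\cF$ is a center at $p$, and:
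\begin{itemize}
\item[$(\ast)$] At every point of $S$, and after any change of base, every center $\cF'$ for $I$ has invariant at least $\inv(x)$. If equality holds, then $\cF \subset \cF'$.
\end{itemize}
\end{proposition}

\begin{proof}
We begin with arbitrary coordinates and treat the degrees $e=d,\ldots,0$ in turn. At any moment, the coordinates of degree greater than $e$, and some of those of degree $e$, are \emph{final} and have weights. Restrict $I$ to the closed fiber over $B_p$, and set the coordinates of degree less than $e$ to zero. Let $w \ge 0$ be least such that each $I_j$ has weighted order at least $j$ when the non-final coordinates of degree $e$ are given weight $w$. If $w=0$, we make these coordinates final, of weight~0, and pass to degree $e-1$.

Suppose $w>0$. The minimum is then attained by a monomial of weight exactly $j$, occurring in some $f \in I_j$, that involves a non-final coordinate of degree $e$. We may take $f$ to be multilinear in the basis vectors of $V$. Differentiate $f$ by all the other factors of the monomial. The result has $V$-degree $e$, and its linear part is non-zero modulo the final coordinates. The subfunctor that it generates thus has an irreducible summand that can replace some of the non-final coordinates. We make this summand final, of weight $w$. Its elements are linear combinations of expressions
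\begin{equation} \label{eq:cert}
\delta_1 \cdots \delta_l f, \qquad f \in I_j,
\end{equation}
where the $\delta_i$ are derivatives by coordinates in use at that moment, of degree at least $e$ and of total weight $j-w$. The basis vectors of $V$ on which the $\delta_i$ depend are dummy indices, so they can be taken in any subspace of finite codimension spanned by basis vectors. The change of coordinates does not lower the weighted order of the restriction of $I$, so the next value of $w$ in degree $e$ is no larger. The process ends after finitely many steps. By Taylor's formula, $\cF$ is then generated at $p$ by $x$ and the Taylor coefficients of $I$, and it is a center.

We now prove $(\ast)$. Consider a point defined over $W \oplus W'$, where $V=W' \oplus V'$. The coordinates $x$ break up according to $V'$-degree. Let $y$ be the coordinates of $\cF'$, and assume $\inv(y) \le \inv(x)$. We prove two statements by descending induction on $(e,w)$:
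\begin{enumerate}
\item The summands of $x^w$ of $V$-degree $e$ lie entirely in $\cF'^w$.
\item The part of $y^w$ of $V'$-degree $e$ may be replaced by the corresponding part of $x^w$.
\end{enumerate}
There is nothing to do for $w=0$, so let $w>0$. For (a), use \eqref{eq:cert} with the dummy indices in $V'$. It suffices to see that each $\delta_i$ lowers $\cF'$ by at most the weight of its variable, and we can check this on $y$. Coordinates of $V'$-degree less than $e$ are killed. Those in positions before $(e,w)$ already belong to $x$, and were final when $\delta_i$ was used, so $\delta_i$ acts on them as a partial derivative. The others have degree $e$ and weight at most $w$; they are killed unless the variable of $\delta_i$ has degree $e$, in which case its weight is at least $w$. This proves (a).

By (a), for this and the earlier positions, the part of $x^w$ of $V'$-degree $e$ lies in $\cF'^w$. Its linear part therefore embeds in the corresponding part of $y^w$, modulo coordinates of higher weight. Since $\inv(y) \le \inv(x)$, the embedding is onto, which gives (b). At the end we have $y=x$. The partial derivatives for $x$ then lower $\cF'$ by their weights, so $\cF \subset \cF'$.
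\end{proof}

Put $\inv(p)=\inv(x)$, and put $\inv(p)=\infty$ if $I$ does not vanish at $p$. By $(\ast)$, the sets where $\inv>v$, or $\inv \ge v$, are open. By (F1), there is a least invariant on $U$. If it is finite, we call the points that attain it the \defi{worst} points.

On a chart at a worst point, $\cF$ is trivial at the points that are not worst. At the worst points, it is the smallest center with the least invariant. This description is intrinsic, and it remains valid over the dual numbers (even or odd), so $\cF$ is stable under infinitesimal symmetries. By Lemma~\ref{lem:glue}, these filtrations come from a filtration of $R$, the \defi{canonical center}. It commutes with base change.

We say that $I$ is \defi{finite} if it is finitely generated on $U$, or if $B$ is ordinary. The canonical center is then generated on $U$ in bounded $V$-degree, so we may replace it by a finitely generated filtration.

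\subsection{Termination}

Let $\cM$ be a finitely generated filtration of $B$ that, at each worst point, is either trivial or contains the base part of the canonical center. A \defi{permitted blow-up} is the blow-up $R'$ of the filtration generated by $\cF$ and $\cM$. (To form it we clear denominators, but we suppress this from the notation.) It is smooth on $U'$ over the blow-up $B'$ of $\cM$, with coordinates $x'=x^w s^{-w}$ over the points where the filtration is non-trivial. We replace $I$ by $I'_j=I_j s^{-j}$.

The coordinates $x'$ satisfy $(\ast)$ for $I'$. Indeed, we saw that a derivation in \eqref{eq:cert} of weight $u$ lowers the filtration by at most $u$. Its product with $s^u$ thus extends to the blow-up, and $x'$ is expressed through $I'$ in the same way as before. Consequently, invariants do not decrease. A point over a worst point has the same invariant exactly when the ideals $\cF^\lambda s^{-\lambda}$, for $\lambda>0$, vanish there, and the base part is then generated by the $\fc^\lambda s^{-\lambda}$.

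\begin{proposition} \label{prop:term}
In any sequence of base changes, restrictions to smaller open sets, and permitted blow-ups, the least invariant is eventually constant.
\end{proposition}

\begin{proof}
We use induction on $d$. The least invariant is non-decreasing, and hence so is its top part $\mu(d,-)$. The number of irreducible summands of degree $d$ in the coordinates is bounded. Each of their weights has the form $(j-\sum \alpha_i w_i)/a$, where the $w_i$ are the preceding weights and $a$ is a positive integer. Once the $w_i$ are fixed, such numbers admit no infinite increasing sequence. The top part is thus eventually constant, and we may assume that it is constant. If $d=0$ we are done.

Cover the zero set of $I$ by finitely many charts as in Proposition~\ref{prop:center}. We may ignore those with larger top part. Write one of the others as $S=S^\circ[x,z]$, where $x$ and $z$ are the coordinates of degree $d$ of positive weight and of weight zero, and $S^\circ$ has coordinates of degree less than $d$. Let $I^\circ$ be the marked ideal of $S^\circ$ consisting of the coefficients of $x^\alpha z^\beta$ in elements of $I_j$, placed in order $j-\alpha \cdot w$ whenever this is positive.

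By the proof of $(\ast)$, any center for $I$ with the given top part contains $x$, and is lowered by the expected amounts by derivatives in $x$ and $z$ with dummy indices. By descending induction on $|\alpha|+|\beta|$, it contains $I^\circ$. Conversely, $I$ lies in the filtration generated by $x$ and $I^\circ$. It follows that the points with the given top part are the common zeros of $x$ and $I^\circ$, and that the canonical center at such a point is generated by $x$ and the canonical center of $I^\circ$.

A permitted blow-up is therefore either trivial over $S$, or is obtained from a permitted blow-up of $(S^\circ,I^\circ)$ by adjoining $z$ and the $x^w s^{-w}$. In both cases the description above persists. Our sequence thus induces a sequence of the same kind for $(S^\circ,I^\circ)$, whose open sets are the projections of the open sets of $\{x=0\}$. By induction, its least invariant is eventually constant. There are finitely many charts, so the result follows.
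\end{proof}

\section{Resolution of singularities} \label{s:res}

In this section, a \defi{monomial} is a monomial in the variables $s$ introduced by blow-ups.

\subsection{Controlling the base}

\begin{lemma} \label{lem:smith}
Let $N$ be a finitely generated module over a domain $B$.
\begin{enumerate}
\item $N$ is locally free off $Z(\fa)$, for some non-zero ideal $\fa$.
\item Suppose that $N$ is finitely presented, and fix $\ell \ge 1$. After a sequence of blow-ups of non-zero ideals, there are $\ell$th powers of monomials $t_1,\ldots,t_m$ such that the pullback of $N$ has the following properties on the resulting open set. The module $t_1 \cdots t_m N$ is locally free. If $B_p/\fc$ is a direct summand of $N_p$, then $\fc$ is zero or is generated by $t_1 \cdots t_a$ for some $a \ge 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Sym_B(N)=(B \otimes \Sym E)/I$. Locally, $I$ is generated by linear coordinates $x$ and by forms $Az$ in the remaining linear coordinates, where $A$ vanishes at the point. The canonical center is generated by $x$ and the entries of $A$, in order~1. The worst points thus lie over the points where the fiber of $N$ has the largest dimension. Restricting $\cF^1$ to the zero section gives an ideal $\fs$ of $B$, which is generated by the entries of $A$ at these points and is the unit ideal elsewhere.

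For (a), remove worst points repeatedly. By Proposition~\ref{prop:term}, we reach a non-empty open set on which all fibers have the same dimension. Then $\fs=0$.

For (b), if $\fs \ne 0$, blow it up in order $\ell$, so that $\fs=(t)$ with $t=s^\ell$. The module $tN$ is presented by $A/t$. Passing from $N$ to $tN$ amounts to a permitted blow-up with $\cM$ generated by $t$, followed by the base change that sends the new variable to $t$. Since $A/t$ has a unit entry, the least invariant increases. After finitely many steps we thus have $\fs=0$, and the module is locally free. Finally, let $B_p/\fc$ be a non-zero summand of $N_p$. Then $\fc \subset \fs$, so $\fc=t\fc'$, and $B_p/\fc'$ is a summand of $tN_p$. At the last stage the ideal is zero or the unit ideal.
\end{proof}

The base part of a canonical center is only defined stalk by stalk. The next lemma relates it to a global object.

\begin{lemma} \label{lem:branch}
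In the setting of \S \ref{s:center}, suppose that $I$ is finite, and fix $\lambda>0$. There is a finitely presented $B$-module $N$ such that $B_p/\fc^\lambda$ is a direct summand of $N_p$ for every worst point $p$.
\end{lemma}

\begin{proof}
Take a chart $S$ at a worst point $p$. Let $S_1$ be its quotient by the coordinates of positive weight, and put $\fc_1=\cF^\lambda S_1$. This is a finitely generated ideal, and at worst points it is generated by $\fc^\lambda$. Hence $1 \otimes \fc_1$ vanishes in the stalk of $(S/\cF^\lambda) \otimes_B S_1$ at $(p,p)$. There is therefore an element $g$ of $\Sh(R/\cF^\lambda) \otimes_B S_1$, of $V$-degree~0, with $g(p,p) \ne 0$ and $\fc_1 g=0$. Write the $B$-module $R/\cF^\lambda$ as a filtered colimit of finitely presented modules. Then $g$ and the relation $\fc_1 g=0$ lift to one of them, say $N$.

Let $p'$ be a worst point of $S$ with $g(p',p') \ne 0$. Apply a $B$-algebra retraction $(S_1)_{p'} \to B_{p'}$ to $g$. We obtain an element of $N_{p'}$ that is killed by $\fc^\lambda$. It maps to a unit under the map $N_{p'} \to (R/\cF^\lambda)_{p'} \to B_{p'}/\fc^\lambda$ that sets all coordinates to zero, so it spans the required summand. By (F1), a finite direct sum of such modules $N$ works at all worst points.
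\end{proof}

\begin{proposition} \label{prop:sard}
Let $A$ be a domain, and let $A \to R$ be a map, where $R$ is smooth over $\bC$ of constant dimension on an open set $U$. There is a non-zero ideal $\fa \subset A$ such that $R$ is smooth over $A$, of constant dimension, on $U \setminus Z(\fa)$.
\end{proposition}

\begin{proof}
Write $A=\Sym(E)/\fp$, and apply \S \ref{s:center} to $\fp$, with $B=\bC$. After removing worst points finitely often, all remaining points of $A$ are worst. The ideals $\cF^\lambda$ with $\lambda>0$ then lie in $\fp$, while $\fp \subset \cF^1$. So $A$ is smooth, of constant dimension, off some $Z(\fa)$.

By Proposition~\ref{prop:term}, we can shrink $\fa$ until shrinking it further does not change the largest dimension of a fiber of $\Omega_{R/A}$ on $U \setminus Z(\fa)$. We may assume that this set is non-empty. Present $R$ as a quotient of $A \otimes \Sym(E')$. Let $I$ be a finitely generated ideal that contains the equations of $R$ on $U$, and whose zeros are the points where this largest dimension occurs. We may similarly assume that $I$ has worst points, relative to $A$, off every $Z(\fa')$ with $\fa' \ne 0$. By Lemmas~\ref{lem:branch} and~\ref{lem:smith}(a), the base part vanishes at one of them. There the canonical center cuts out a subscheme of $R$ that is smooth over $A$. So the cotangent space of $A$ injects into that of $R$ at a point where the cokernel is largest. It therefore injects at every point of $U \setminus Z(\fa)$.
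\end{proof}

\subsection{The algorithm}

\begin{proposition} \label{prop:alg}
Let $B$ be a domain, let $B \to R$ be smooth on $U$, and let $I$ be a finite ideal with least invariant $v<\infty$. There is a finite sequence of
\begin{itemize}
\item[(i)] blow-ups of non-zero ideals of $B$, and
\item[(ii)] permitted blow-ups in which $\cM$ is generated by a monomial,
\end{itemize}
after which the base part is zero at every point with invariant $v$.
\end{proposition}

\begin{proof}
Clear denominators, so that the base part is generated by $\fc^1,\ldots,\fc^j$. Apply Lemma~\ref{lem:smith}(b), with $\ell=j!$, to the sum of the modules given by Lemma~\ref{lem:branch}. At each worst point, each $\fc^\lambda$ is then zero or equal to $(\mu^\lambda)$, for $\mu$ in a fixed finite set of monomials. Apply Lemma~\ref{lem:smith}(b) again, to $\bigoplus B/(\mu)$. We obtain monomials $t_1,\ldots,t_m$ such that, for $i=1$, the base part at each worst point is generated by some elements
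\[
(t_i t_{i+1} \cdots t_{a(\lambda)})^\lambda \text{ in order } \lambda, \qquad a(\lambda) \ge i.
\]
Suppose that this holds for some $i$. The blow-up with $\cM$ generated by $t_i$ in order~1 is then permitted. At a point of the blow-up with invariant $v$, the coordinates of positive weight vanish, and so $t_i/s$ is a unit. Thus the same description holds for $i+1$. For $i=m+1$ it says that the base part is zero.
\end{proof}

If points with invariant $v$ remain, we can now perform
\begin{itemize}
\item[(iii)] the permitted blow-up with $\cM=0$,
\end{itemize}
which removes all of them. By Proposition~\ref{prop:term}, this whole procedure can be repeated only finitely many times. We call it \defi{the algorithm}.

Suppose that $R$ is smooth over an ordinary algebra $O$ on $U$. A \defi{regular center} is a finitely generated filtration $\cF$ of $R$, containing a finitely generated filtration $\cM$ of $O$, that at each point of $U$ is either trivial or generated by $\cM$ and weighted coordinates.

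\begin{corollary} \label{cor:princ}
Let $R$ be smooth over $\bC$ on $U$, and let $I$ be any ideal. After a sequence of blow-ups of regular centers, $I$ is generated on the open set by a monomial. For each of the centers, $I \subset \cF^1+\sqrt{\cM^1}\,R$ on the open set.
\end{corollary}

\begin{proof}
Run the algorithm, starting with $B=\bC$, until the least invariant is $\infty$. The base remains an ordinary algebra spanned by Laurent monomials. In steps (ii) and (iii) we have $I \subset \cF^1$. Consider a step (i), and let $e$ be the product of the variables introduced by earlier steps (ii) and (iii). Then $I \subset (e)$. The ideal $\cM^1$ is homogeneous and non-zero, so it contains a monomial. By induction, no variable vanishes where $e \ne 0$. Thus $e$ vanishes wherever $\cM^1$ does, and $e \in \sqrt{\cM^1}$ locally.
\end{proof}

\begin{corollary} \label{cor:res}
Let $Y$ be a domain containing an ordinary algebra $O$. After a sequence of blow-ups of non-zero filtrations, $Y$ is smooth on the resulting open set over an ordinary algebra that contains $O$ and the new variables.
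\end{corollary}

\begin{proof}
Write $Y=(O \otimes \Sym E)/I$. The invariant takes a constant value $v$ on a non-empty open set of $Y$. By (F2) and semicontinuity, it is at most $v$ on all of $Y$. Run the algorithm until the least invariant is $v$, and then apply Proposition~\ref{prop:alg}. The canonical center now cuts out a subscheme that is smooth over the base. Where the variables are non-zero, it has the same points as $Y$, and so it equals $Y$, as in the proof of Proposition~\ref{prop:sard}. The variables are non-zerodivisors both on this subscheme and on the blow-up of $Y$. The two therefore coincide.
\end{proof}

We also need the following classical fact.
\begin{itemize}
\item[(F4)] Let $O$ be a non-zero ordinary algebra, and let $O_1,\ldots,O_r$ be ordinary $O$-algebras. There is a non-zero ideal $\fj \subset O$ whose blow-up is smooth (possibly empty), and over which the strict transforms of the $O_i$ are flat.
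\end{itemize}
If $O$ is not reduced, take the nilradical. Otherwise combine flattening by blow-up \cite[5.2.2]{RG} with functorial resolution of singularities \cite[Ch.~3]{Ko}. The flattening ideal can be made homogeneous by replacing it with the sum of its translates under the grading torus, since flatness can be checked after a generic translation.

\subsection{Models}

Let $P=\Sym(F)$, with $F$ in multidegree $1 \in \bZ$.

\begin{theorem} \label{thm:model}
Let $P \to R$ be a tower in which $R$ is smooth over $\bC$, of constant dimension, on $U$. Let $\fp \subset P$ be a prime such that $\fp R=0$ on $U$. Insert a dummy level between $P$ and $R$. There is a sequence of blow-ups at the middle level, with variables $t$, and at the top level, with variables $s$, such that the resulting tower $P \to \tilde{P} \to \tilde{R}$ has the following properties.
\begin{enumerate}
\item There is a finitely generated ideal $\fa \not\subset \fp$ of $P$ such that $\fa t^{-1} \subset \tilde{P}$ and $\fa s^{-1} \subset \tilde{R}$ for each of the variables.
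\item The image $Y$ of $\tilde{P}$ in $(P/\fp)[t^{\pm 1}]$ is smooth, on its open set, over an ordinary algebra containing the variables $t$.
\item On its open set, $\tilde{R}$ is a flat $Y$-algebra with mild fibers.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A=P/\fp$, and work modulo $\fp$ for now. Present $R$ as a quotient of $A \otimes \Sym(E)$, and remove the points of $R$ outside $U$. By Proposition~\ref{prop:sard}, $R$ is smooth over $A$ off some $Z(\fa_0)$. It is defined there by a finitely generated ideal $I$, with a constant invariant $v$. Blow up $\fa_0$, run the algorithm with $B=A$ while the least invariant is less than $v$, and then apply Proposition~\ref{prop:alg}. All of these blow-ups are made at the top level. Step (iii) never occurs, because a center that is smooth over $B$ contains points where all variables are non-zero, and these have invariant $v$.

The canonical center now cuts out a subscheme that is smooth over $B$ and agrees with $R$ where the variables are non-zero. As before, it equals the blow-up of $R$. So this blow-up is smooth over a domain $B \subset A[s^{\pm 1}]$.

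The algebra $B$ is generated over $A$ by finitely many subspaces $\fb_\nu s^{\beta_\nu}$ with $0 \ne \fb_\nu \subset A$. Blow up the ideals $(\fb_\nu)$ at the middle level, with variables $t_\nu$, and apply Corollary~\ref{cor:res} with $O=\bC[t_\nu]$. We obtain $Y$, smooth over an ordinary algebra $O$. Put $O'=O[s,t_\nu s^{\beta_\nu}]$. On the open set of $Y$, the algebra generated by $Y$ and $B$ is $Y \otimes_O O'$. By (F4), after one more blow-up at the middle level, $O'$ is flat over $O$. The top algebra is obtained by base change from $B$, so it is smooth over $Y \otimes_O O'$. This gives (b) and (c).

Each filtration that we blew up contains a non-zero ideal of $A$ multiplied by a monomial. By induction, it contains a non-zero ideal of $A$, which we include among its generators. Finally, lift all the generators from the quotients by $\fp$. This does not change the top algebra on its open set, and it gives (a).
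\end{proof}

\section{The vanishing theorem} \label{s:van}

\subsection{Statement}

Throughout this section we fix a tower that is regular from level~0. A \defi{bundle} is a finitely generated $R_r$-module that is locally free on $U$.

\begin{theorem} \label{thm:van}
Let $M' \to M$ be a map of bundles that is injective on $U$ and whose cokernel is a bundle. Then $M'_\chi \to M_\chi$ is injective for all admissible $\chi$.
\end{theorem}

\begin{corollary} \label{cor:kos}
Let $F \to R_r$ be a homogeneous map whose image has no zeros on $U$, and let $M$ be a bundle. Then $\Tor_q^{\Sym F}(M,\bC)_\chi=0$ for all standard $q$ and all admissible $\chi$.
\end{corollary}

\begin{proof}
The Koszul complex $K=\bigwedge^\bullet F \otimes M$ is contractible on $U$. Apply the theorem to the map $K_q/dK_{q+1} \to K_{q-1}$.
\end{proof}

\subsection{Resolutions} \label{ss:resol}

For each $i$, choose a rational polyhedral cone around $\omega_i$, and a rational linear form $\ell_i$ that is positive on it. Let $\sigma'$ consist of the $\chi$ whose components lie in these cones and satisfy $\ell_{i+1}(\chi_{i+1}) \le \delta \ell_i(\chi_i)$. If the cones and $\delta$ are small, then Lemma~\ref{lem:cone} and overspill show that, for $\chi \in \sigma'$ with $\chi_r \ne 0$, we have $\chi \in c(p)$ if and only if $p \in U$. Let $\sigma$ be defined in the same way, using strictly smaller cones and a smaller $\delta$. We call $\chi \in \sigma$ \defi{deep} if $\chi_r$ is infinite. Admissible multidegrees are deep, and the second statement of Lemma~\ref{lem:cone} holds for deep ones.

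Replace the $R_i$, and all modules, by their parts with multidegree in $\sigma'$. These are finitely generated by Gordan's lemma, and nothing changes on the $U_i$. We can now write $R_i=\Sym(F_0 \oplus \cdots \oplus F_i)/I_i$, where the multidegrees of $F_i$ lie in $\sigma'$ and have non-zero $i$th component. Put $T=\Sym(F_0 \oplus \cdots \oplus F_r)$. Let $U^+$ be the open set of $T$ obtained by removing the points of $R_r$ outside $U$.

\begin{lemma} \label{lem:localres}
There is a number $c$ with the following property. At each $p \in U$, there are subfunctors $a_i \subset (I_i)_p$, with linearly independent derivatives in the variables $F_i$, such that $(R_r)_p$ has a free resolution $K(a) \otimes L$ over $T_p$. Here $K(a)$ is the Koszul complex on $a=\bigoplus a_i$, and $L$ is a complex of length less than $c$, generated in $V$-degree~$0$, whose differential is independent of $a$ in a system of coordinates containing $a$.
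\end{lemma}

\begin{proof}
The chain of stalks is mild; let $Q_\bullet$ be as in the definition. Suppose that the kernel of $Q_i \to (R_i)_p$ contains a part $v$ of a system of coordinates of $Q_i$ over $Q_{i-1}$. We can then divide $Q_i,\ldots,Q_r$ by $v$, which removes a tensor factor $\bigwedge v$ from the Tor groups. So we may assume that there is no such $v$. The maps from the stalks of $\Sym(F_0 \oplus \cdots \oplus F_i)$ then lift to compatible surjections onto the $Q_i$, whose kernels are generated by subfunctors $a_0,\ldots,a_i$ as required. Take $L$ to be the minimal resolution over $Q_r$.
\end{proof}

By Lemma~\ref{lem:glue}, we can choose maps $g_i \colon E_i \to I_i$, with $E_i$ of finite length, that generate $I_i$ on $U_i$ and together generate $I_r$ on $U^+$. Put $E=\bigoplus E_i$, and let $\overline{T}$ be the quotient of $T$ by the images of the $g_i$.

A \defi{resolution} of a bundle $M$ is a complex $C$ of finitely generated free $T$-modules, in homological degrees $\ge 0$, with a map to $M$ that is a quasi-isomorphism on $U^+$. Any such complex that maps to $M$ can be enlarged to a resolution, by adding generators degree by degree. Indeed, by Lemma~\ref{lem:localres}, the lowest homology of the cone is generated on $U^+$ in bounded $V$-degree, so Lemma~\ref{lem:glue} applies. At the same time we can arrange that there are maps $\theta_i \colon E_i \otimes C_q \to C_{q+1}$ with
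\[
d\theta_i+\theta_i d=g_i.
\]
To do so, note that $g_i-\theta_i d$ takes values in the cycles, and add $E_i \otimes C_q$ to $C_{q+1}$.

Differentiating $d$ and $g_i$ in the variables $F_i$ gives maps
\[
\iota_i \colon C_q \to F_i \otimes C_{q-1}, \qquad J_i \colon E_i \otimes T \to F_i \otimes T.
\]
We write $\iota$ and $\theta$ for the sums of the $\iota_i$ and of the $\theta_i$. Their components are indexed by basis vectors $x$ of the $F_i$ and $e$ of the $E_i$. Over $\overline{T}$, all of these are chain maps, up to sign. Differentiating the identities for $d^2$ and $d\theta+\theta d$ gives homotopies
\begin{equation} \label{eq:cliff}
\iota_x \iota_y+\iota_y \iota_x \simeq 0, \qquad \iota_x \theta_e+\theta_e \iota_x \simeq \partial_x g_e.
\end{equation}

Decompose the $F_i$ into homogeneous blocks. Consider the sets $\Sigma$ of blocks whose multidegrees span a cone containing some $\chi \in \sigma'$ with $\chi_r \ne 0$. For a positive integer $\nu$, put
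\[
\fb=\bigoplus_\Sigma \bigotimes_{G \in \Sigma} G^{\otimes \nu},
\]
and let $\beta \colon \fb \otimes T \to T$ be multiplication. The image of $\beta$ vanishes outside $U^+$.

\begin{lemma} \label{lem:ident}
Fix a bounded range of homological degrees. For $\nu$ large, there are chain maps $\phi_l$, $\psi_j$, and $\phi$ over $\overline{T}$, defined in this range, such that:
\begin{enumerate}
\item $\beta \iota_i^c \simeq \sum_{l=1}^c J_i^{(l)} \phi_l+\sum_{j>i} \psi_j \iota_j$, where $J_i^{(l)}$ is $J_i$ mapping to the $l$th factor of $F_i^{\otimes c}$;
\item $\beta \simeq \phi \iota$ in homological degrees at least $c$.
\end{enumerate}
If $M=0$, then $\beta$ is null-homotopic over $T$ in this range.
\end{lemma}

\begin{proof}
We first prove the statements in a stalk, without the factor $\beta$. The last one is clear, and $\overline{T}$ vanishes on $U^+ \setminus U$. So let $p \in U$. A homotopy equivalence commutes with $\iota$ up to homotopy, so we may replace $C_p$ by $K(a) \otimes L$, tensored with the generators of $M_p$.

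Extend each derivation $\partial_x$, for $x$ in $F_i$, to a derivation $\delta_x$ that kills $a_j$ for $j>i$, by adding derivatives in the variables $F_j$ with $j>i$. Then $\iota_i$ is the sum of three terms: the derivative by $\delta$ of the differential of $K(a)$, which factors through $J_i$ over $\overline{T}$; the derivative of the differential of $L$, whose $c$th power is zero; and a combination of the $\iota_j$ with $j>i$. Expand $\iota_i^c$, and move the factors $\iota_j$ to the right using \eqref{eq:cliff}. This gives (a). For (b), note that $\sum_a (a \wedge -) \circ \partial_a d$ is multiplication by the Koszul degree. This is a chain map over $\overline{T}$, and it is invertible in homological degrees at least $c$.

To globalize, let $X$ have finite length and let $N$ be a module, and put
\[
\uHom(X,N)(W)=\Hom_{\GL(V)}(X(V),N(W \oplus V)).
\]
This is a $T$-module, and maps $\fb \to \uHom(X,N)$ correspond to maps $\fb \otimes X \to N$. Each of our statements, without $\beta$, asks for a solution of finitely many $T$-linear equations between modules of this form. The obstruction is an element of a cokernel, and we have shown that it vanishes on $U^+$. By (F3), it is killed by $\fb$ when $\nu$ is large.
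\end{proof}

\subsection{Operators}

Fix a deep $\chi$. Group together the levels $i$ for which the sizes $|\chi_i|$ have finite ratios. Lemmas~\ref{lem:localres} and~\ref{lem:ident} remain valid for the grouped variables. We may thus assume that the levels have sizes $n_0 \gg \cdots \gg n_r \gg 1$. A monomial of multidegree $\chi+O(1)$ has $O(n_i)$ factors from $F_i$.

Evaluate all functors on $\bC^N$, where $N$ is larger than the polynomial degrees that occur. Give functors of finite length the Hermitian forms obtained by embedding them in sums of tensor powers. Give $T$ the Fock inner product for which the adjoint of a unit vector $x \in F_i$ is $n_i^{-1} \partial_x$. If $m \colon F_i \otimes T \to T$ is multiplication, then $mm^*$ is the degree in $F_i$ divided by $n_i$. Any map $\phi \colon X \otimes T \to X' \otimes T$ of finitely generated free modules is built from such maps and constant maps. Its norm in multidegree $\chi$ is therefore bounded, independently of $\chi$ and $N$.

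Let $\psi \colon Y \otimes T \to Y' \otimes T$ be a second map. As operators from $X \otimes Y' \otimes T$ to $X' \otimes Y \otimes T$, we have
\begin{equation} \label{eq:wick}
\psi^* \phi-\phi \psi^*=\sum_{\alpha \ne 0} \frac{(-1)^{|\alpha|+1}}{\alpha!\, n^\alpha} (\partial^\alpha \psi)^* (\partial^\alpha \phi),
\end{equation}
where $n^\alpha$ has a factor $n_i$ for each derivative in $F_i$. The sum of the products $(\partial^\alpha \psi)^*(\partial^\alpha \phi)/\alpha!$ with a given number of derivatives at each level is a map of free modules followed by the adjoint of another, so it is bounded. No trace is taken, which is why $N$ does not appear. In particular, \eqref{eq:wick} is $O(n_i^{-1})$ if $\phi$ or $\psi$ involves only the variables $F_0,\ldots,F_i$.

Let $\cH(X \otimes T)$ be the Hilbert space of bounded vectors in $(X \otimes T)_\chi$, modulo infinitesimal ones. On these spaces, $\phi$ and $\psi^*$ commute.

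The operator $\beta\beta^*$ is invertible on $\cH$. Indeed, it acts on a monomial by a sum over $\Sigma$ of products of normalized falling factorials of its degrees in the blocks of $\Sigma$. The blocks in which the degree of the monomial is comparable to the corresponding $n_i$ contribute a multidegree in $\sigma'$. They therefore form one of the sets $\Sigma$, and this term of the sum is not infinitesimal.

\begin{proposition} \label{prop:high}
Let $C$ be a resolution of a bundle. Then $H_q(C)_\chi=0$ for all standard $q \ge (r+2)c$ and all deep $\chi$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a cycle $u \in (C_q)_\chi$ of norm~1 that is orthogonal to the boundaries. If the bundle is zero, then $\beta\beta^*u=(dh+hd)\beta^*u$ is orthogonal to $u$ in $\cH$, which is impossible; this holds for every $q$. Enlarging a resolution thus does not change its homology in multidegree $\chi$, and we may assume that the maps $\theta_i$ exist.

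\textit{Step 1: a null-homotopic operator.} Put $\kappa=\sum J_i^* \iota_i \colon C_q \to E \otimes C_{q-1}$, and define
\[
h=\sum n_i \theta_i g_i^*, \qquad \sN=\sum n_i g_i g_i^*, \qquad \sB=\theta\kappa.
\]
Since $g_i$ involves only $F_0,\ldots,F_i$, formula \eqref{eq:wick} gives
\[
dh+hd=\sN+\sum n_i \theta_i (g_i^* d-d g_i^*)=\sN+\sB+o(1).
\]
The operator $\sN$ is non-negative, and $\sB$ is bounded. Fix a standard $\lambda>\|\sB\|+1$, and put $\sR=\lambda(\lambda+dh+hd)^{-1}$. This changes cycles by boundaries, so
\begin{equation} \label{eq:one}
\langle \sR^m u,u \rangle=1 \qquad \text{for all $m$.}
\end{equation}

Put $\rho=(\lambda+\sN)^{-1}$. Then $\|g_i^* \rho\|=O(n_i^{-1/2})$. Let $f$ be a map of free modules, or the adjoint of one. Its commutators with $g_i$ and $g_i^*$ are $O(n_i^{-1})$, so $[\rho,f]=\rho[f,\sN]\rho$ is infinitesimal. Thus $\rho$ commutes on $\cH$ with all such $f$, and $\sR=\lambda\rho(1+\sB\rho)^{-1}$ there.

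Let $\cH_0 \subset \cH$ be the common kernel of the $g_i^*$. It is preserved by all the operators $f$. It contains the image of $\rho$, so $\sR$ vanishes on its orthogonal complement. Moreover, $g_i$ acts by zero on the spaces $\cH_0$, since $g_i^*$ can be moved past $g_i$ in the product $g_i^* g_i$. Hence maps and homotopies over $\overline{T}$ act on these spaces. Let $\sH_q(X)$ be the kernel of $d$ modulo the closure of its image, in degree $q$ of the complex $\cH_0(X \otimes C)$. We identify it with the space of cycles orthogonal to the boundaries. The relations \eqref{eq:cliff}, and those of Lemma~\ref{lem:ident}, become equalities on these Hilbert spaces.

We will show that the spectrum of $\sB$ on $\sH_q(\bC)$ lies in the open right half-plane. Now $\rho$ commutes with $\sB$ and has spectrum in $[0,1/\lambda]$, and $|\lambda t/(1+bt)|<1$ whenever $0 \le t \le 1/\lambda$ and $\operatorname{Re} b>0$. It will follow that $\sR$ has spectral radius less than~1 on $\sH_q(\bC)$, which contradicts \eqref{eq:one}.

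\textit{Step 2: eigenvectors are killed by $\kappa$.} If the claim fails, then the spectrum has a boundary point $\mu$ with $\operatorname{Re} \mu \le 0$, and this is an approximate eigenvalue. Replace the spaces $\sH$ by their ultrapowers, which preserves all identities between operators. We then have a vector $v \ne 0$ with $\sB v=\mu v$.

By \eqref{eq:cliff}, the components $\kappa_e$ anticommute, and
\[
\kappa_e \theta_{e'}+\theta_{e'} \kappa_e=\sQ_{e,e'}, \qquad \sQ_{e,e'}=\sum_{x \in F_i} (\partial_x g_e)^* \partial_x g_{e'} \quad (e \in E_i).
\]
The operator $\sQ$ carries $E_j$ into $\bigoplus_{i \le j} E_i$, and its diagonal blocks are the $J_i^* J_i$. These relations give
\[
\kappa^l \sB=(\sB+\sQ_1+\cdots+\sQ_l) \kappa^l,
\]
where $\sQ_a$ acts on the $a$th factor of $E^{\otimes l}$. Let $l$ be maximal with $\kappa^l v \ne 0$. Then $\sB$ kills $\kappa^l v$, so this is an eigenvector of $\sum \sQ_a$ with eigenvalue $\mu$. Take a non-zero component $v'$ of it, belonging to $E_{j_1} \otimes \cdots \otimes E_{j_l}$, with $\sum j_a$ maximal. Then $\sum_a J_{j_a}^* J_{j_a} v'=\mu v'$. If $l>0$, positivity shows that $J_{j_1} v'=0$. But $v'$ lies in the image of $J_{j_1}^*$, so $v'=0$. We conclude that $l=0$, that is, $\kappa v=0$.

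\textit{Step 3: $\kappa$ is injective.} Suppose that $v'$ is killed by $\kappa$, and by $\iota_j$ for all $j>i$. Since the components of $\iota$ anticommute, $\iota_i^c v'$ is killed by $J_i^*$ in each of its factors. The same is then true of $\beta\beta^* \iota_i^c v'$. Applying Lemma~\ref{lem:ident}(a) to $\beta^* v'$ shows that this vector lies in the sum of the images of the $J_i^{(l)}$. It is therefore zero, and so $\iota_i^c v'=0$.

Now apply to $v$ the highest power of $\iota_r$ that does not kill it, then the highest such power of $\iota_{r-1}$, and so on. Each exponent is less than $c$. We obtain a non-zero vector $v'$, in homological degree at least $c$, with $\iota v'=0$. By Lemma~\ref{lem:ident}(b) we have $\beta\beta^* v'=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:van}}

We claim that $C_\chi \to M_\chi$ is a quasi-isomorphism in standard degrees, for every resolution $C$ of a bundle $M$ and every deep $\chi$. It is surjective by Lemma~\ref{lem:cone}. Let $H$ be $H_q(C)$ if $q>0$, and the kernel of $H_0(C) \to M$ if $q=0$. We prove $H_\chi=0$ by descending induction on $q$, starting from Proposition~\ref{prop:high}.

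Choose a standard $\chi^0 \in \sigma$, with non-zero last component, such that $X=T_{\chi^0}$ has no zeros on $U$. Then $X$ has finite length and vanishes outside $U^+$. Consider the multiplication map $M \to \uHom(X,M)$. The stalk of the target at $p$ is obtained from $M_p$ by replacing $V$ with $V \oplus V'$ and taking the multiplicity space of $X(V')$. Now $(R_r)_p$ is a polynomial ring over its part of $V$-degree~0, by Lemma~\ref{lem:localres}. It follows that $\uHom(X,M)$ is a bundle, and locally contains $M \otimes_{R_r} \uHom(X,R_r)$ as a summand. The image of~1 in $\uHom(X,R_r)$ is non-zero in the fiber at $p$, since $X$ does not vanish at $p$. Thus multiplication is injective on $U$, and its cokernel is a bundle.

The cone of $C \to \uHom(X,C)$ is a resolution of this cokernel. By induction, its homology in degree $q+1$ vanishes in deep multidegrees. Hence no non-zero subfunctor of $H$ of deep multidegree is killed by $X$. On the other hand, if $H_\chi \ne 0$, then it is killed by some (non-standard) power of $X$, by (F3). The last non-zero product $X^m H_\chi$ has the deep multidegree $\chi+m\chi^0$. This is a contradiction, and the claim follows.

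To prove the theorem, enlarge a resolution $C'$ of $M'$ to a resolution $C$ of $M$. Then $C/C'$ is a resolution of the cokernel, so $H_1(C/C')_\chi=0$. \qed

\section{Noetherianity} \label{s:main}

\subsection{Relative towers}

Let $P=\Sym(F)$, with $F$ in multidegree $1 \in \bZ$. A \defi{relative tower} is a tower with $R_0=P$ and $\omega_0=1$ that is regular from level~1, together with a bundle $M$. Nothing is assumed about the singularities of $P \to R_1$. It lies \defi{over} a closed set $X=Z(I)$ of $P$ if $U_1$ maps into $X$. We abbreviate $\Tor_q^P(M,\bC)$ to $\Tor_q(M)$. A relative tower is \defi{acyclic} if $\Tor_q(M)_\chi=0$ for all standard $q$ and admissible $\chi$.

\begin{lemma} \label{lem:blow}
Consider a relative tower and a regular center $(\cF,\cM)$ in $R_1$. The blow-up is a relative tower. There is a collection of relative towers, the \defi{pieces}, whose first level is obtained from $O_1/\cM^1 \to R_1/\cF^1$ by dividing by an ideal of $O_1$, with the following property. If the pieces are acyclic, then for any $q$, any admissible $\chi$, and all small $\epsilon>0$, the map
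\[
\Tor_q(M')_{(\chi,j)}=\Tor_q(\cF^j M)_\chi \to \Tor_q(M)_\chi, \qquad j=\lfloor \epsilon |\chi_1| \rfloor,
\]
is surjective.
\end{lemma}

\begin{proof}
Filter $O_i$ by $\cM$ and $R_i$ by $\cF$, and let bars denote the quotients by $\cM^1$ and $\cF^1$. Locally, $R_1 \otimes_{O_1} O_i$ is smooth over $O_i$, with weighted coordinates $x$. Its blow-up is thus smooth over the blow-up of $O_i$. Its associated graded algebra is the polynomial ring over $\overline{R}_1 \otimes \gr O_i$ in the coordinates of positive weight. By flatness, the blow-ups and associated graded objects of $R_i$ and $M$ are obtained from these by base change. In particular, the blow-up is a relative tower.

By overspill, it suffices to show that $\Tor_q(\gr_j M)_\chi=0$ for all $j \ll |\chi_1|$. Suppose that $j$ is infinite, with $|\chi_i| \gg j \gg |\chi_{i+1}|$ (where the last condition is omitted if $i=r$). Then $(\chi,j)$ is admissible for the tower
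\[
P \to \overline{R}_1 \to \cdots \to \overline{R}_i \to \gr R_i \to \cdots \to \gr R_r.
\]
By the first paragraph, this is regular from level~1, with ordinary algebras $\overline{O}_l$ and $\gr O_l$, and $\gr M$ is a bundle on it. If $j$ is comparable to $|\chi_i|$ for some $i \ge 2$, we omit $\overline{R}_i$ and use a direction $(\omega_i,\lambda)$ with $\lambda>0$. Finally, suppose that $j$ is finite. Filter $\gr O_r/\gr_{>j} O_r$ by ideals whose successive quotients have the form $\overline{O}_r/\fj$. By flatness, this filters $\gr_j M$ with quotients that are bundles over the algebras $\overline{R}_r/\fj$. These towers are the pieces.
\end{proof}

\begin{lemma} \label{lem:wall}
Let $\fp$ be a prime of $P$, and suppose that all relative towers over proper closed subsets of $Z(\fp)$ are acyclic. Consider a tower $P \to R_1 \to \cdots \to R_r$ and a module $M$ that become a relative tower over $Z(\fp)$ after trimming. Suppose that $R_1$ is obtained from $P$ or $P/\fp$ by blow-ups, with integral direction $\tau$. Suppose also that each of their variables $t$ belongs to $O_1$, is a non-zerodivisor on $M$, and divides an ideal $\fa \not\subset \fp$ of $P$. Then for each $q$ there is a standard integer $C$ such that
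\[
\Tor_q(M)_{(n,\,Ck\tau,\,\chi_2,\ldots,\chi_r)}=0
\]
whenever $(\chi_2,\ldots,\chi_r)$ is admissible for the upper levels and $n \gg k$. Here $k=\lceil |\chi_2| \rceil$, or $k=1$ if $r=1$.
\end{lemma}

\begin{proof}
Write $\chi(l)=(n,l\tau,\chi_2,\ldots,\chi_r)$. Dividing by the monomial $t^\tau$ gives a relative tower over $Z(\fp+\fa)$, which is acyclic. By overspill, there is a standard $C$ such that $\Tor_q(M/t^\tau M)_{\chi(l)}=0$ for $Ck \le l \le n/C$. In this range, multiplication by $t^\tau$ maps $\Tor_q(M)_{\chi(l+1)}$ onto $\Tor_q(M)_{\chi(l)}$. Now take $l=\lfloor \epsilon n \rfloor$, for a small standard $\epsilon$. Then $\chi(l)$ is admissible for the tower in which the first two levels are merged. This tower is regular from level~0, so $\Tor_q(M)_{\chi(l)}=0$ by Corollary~\ref{cor:kos}.
\end{proof}

\begin{theorem} \label{thm:acyclic}
Every relative tower is acyclic.
\end{theorem}

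\begin{proof}
We prove this for towers over $X$, by noetherian induction on $X$. If $F$ vanishes on $X$, then $U$ is empty, and Lemma~\ref{lem:cone} applies. Otherwise, let $Z(\fp)$ be an irreducible component of $X$.

\textit{Step 1: reduction to $O_i=\bC$.} Blow up the ideal $\fj \subset O_1$ given by (F4). In the pieces, $O_1$ is replaced by proper quotients. In the blow-up, $O_1$ is smooth and the $O_i$ are flat over it, at the relevant points. Thus $R_1$ is smooth over $\bC$, and the $R_i$ are flat over $R_1$, with mild fibers by Lemma~\ref{lem:mild}. We can therefore replace every $O_i$ by $\bC$. By Lemma~\ref{lem:blow} and noetherian induction on $O_1$, we are reduced to towers with $O_i=\bC$. The nilradical of the original algebra $O_1$ is zero on the open sets of these towers.

\textit{Step 2: reduction to $\fp=0$ on $U_1$.} Apply Corollary~\ref{cor:princ} to $\fp R_1$. On the final blow-up, $\fp$ is generated by a non-zerodivisor. The points not over $Z(\fp)$ are thus dense, so this tower lies over the union of the other components of $X$, and is acyclic. On each piece, $\fp$ lies in the ideal generated by the nilradical of $O_1$. Applying Step~1 to the pieces, we are reduced to towers with $O_i=\bC$ and $\fp R_1=0$ on $U_1$. We may then assume that $X=Z(\fp)$.

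We may also assume that $U_1$ has constant dimension. Indeed, the locus of a given dimension is open and closed. It is cut out by a finitely generated ideal $J$, by Lemma~\ref{lem:glue}, and we can treat $JM$ and $M/JM$ separately after trimming.

\textit{Step 3: passing to a model.} Fix $q$ and an admissible $\chi=(n,\chi_1,\ldots,\chi_r)$, and put $k=|\chi_1|$. Let $N$ be the $P$-module $\bigoplus_a M_{(a,\chi_1,\ldots,\chi_r)}$. We must show that $\Tor_q(N)_n=0$.

Apply Theorem~\ref{thm:model} to $P \to R_1$, and carry the upper levels along. We obtain a tower $P \to \tilde{P} \to \tilde{R}_1 \to \cdots \to \tilde{R}_r$ and a module $\tilde{M} \subset M[t^{\pm 1},s^{\pm 1}]$. By flatness, the upper levels and $\tilde{M}$ are obtained by base change on their open sets. After trimming $\tilde{P}$ so that it agrees with $Y$ on its open set, this is a relative tower, by Lemma~\ref{lem:mild}.

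Extend $\chi_1$ to a multidegree $\tilde{\chi}_1$ in the direction of $\tilde{R}_1$; the new entries are positive and of size $O(k)$. By Lemma~\ref{lem:wall}, there is an $l=O(k)$ such that the $P$-module $\tilde{N}=\bigoplus_a \tilde{M}_{(a,l\tau,\tilde{\chi}_1,\chi_2,\ldots,\chi_r)}$ has $\Tor_q(\tilde{N})_n=0$. Setting the variables equal to~1 embeds $\tilde{N}$ in $N$. By Theorem~\ref{thm:model}(a),
\begin{equation} \label{eq:sandwich}
\fa^m N \subset \tilde{N} \subset N \qquad \text{for some $m=O(k)$.}
\end{equation}

\textit{Step 4: removing the poles.} Return to the original tower, and apply Corollary~\ref{cor:princ} to $\fa R_1$. The pieces lie over $X \cap Z(\fa)$, so they are acyclic. By Lemma~\ref{lem:blow}, we obtain a relative tower $(R'_\bullet,M')$, an admissible multidegree $\chi'$, and a corresponding $P$-submodule $N' \subset N$, such that $\Tor_q(N')_n \to \Tor_q(N)_n$ is surjective.

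On $U'_1$, the ideal $\fa$ is generated by a monomial $e \in O'_1$, which is a non-zerodivisor. The associated graded algebra $\gr_\fa R'_i$ is thus locally a polynomial ring in one variable over $R'_i/(e)$, and $\gr_\fa M'$ is locally free over $\gr_\fa R'_r$. We claim that $\Tor_q(\fa^j N'/\fa^{j+1}N')_n=0$ for all $j<m$. For $j \ll k$, this group belongs to a relative tower over $X \cap Z(\fa)$, formed as in Lemma~\ref{lem:blow}. Otherwise $j$ is comparable to $k$, because $m=O(k)$. We then use
\[
P \to \gr_\fa R'_1 \to \cdots \to \gr_\fa R'_r,
\]
with a direction $(\omega'_1,\lambda)$ at level~1. The generators of $\fa$ have multidegree zero at level~1 of $R'_\bullet$, so the projected cones are products, and this is a tower for every $\lambda>0$. It is regular from level~1, with ordinary algebras $O'_i/(e)$, and it lies over $X \cap Z(\fa)$. The claim follows by induction.

We conclude that $\Tor_q(\fa^m N')_n \to \Tor_q(N)_n$ is surjective. By \eqref{eq:sandwich}, it factors through $\Tor_q(\tilde{N})_n=0$.
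\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first show that every finitely generated graded $P$-module is finitely presented, by noetherian induction on a closed set $X$ containing its support. Finitely presented modules are closed under extensions. It suffices to treat modules $M$ over $A=P/\fp$, where $Z(\fp)$ is a component of $X$. Indeed, the case $M=A$ shows that these primes are finitely generated, and by (F3) any module supported in $X$ is killed by a product of them. We may thus assume that $X=Z(\fp)$. If $F \subset \fp$, then $M$ has finite length and is finitely presented, so assume $F \not\subset \fp$.

By Lemmas~\ref{lem:smith}(a) and~\ref{lem:glue}, there is a surjection onto $M$ from a finitely presented $A$-module that is an isomorphism off some $Z(\fa_0)$, with $\fa_0 \ne 0$. Blow up $\fa_0$, and apply Lemma~\ref{lem:smith}(b) to this module. Then apply Corollary~\ref{cor:res}, with $O$ generated by the variables introduced so far. We obtain a relative tower $P \to Y$, whose bundle is the $Y$-submodule $\tilde{M} \subset M[t^{\pm 1}]$ generated by $M$. As in Theorem~\ref{thm:model}, each variable divides a non-zero ideal $\fa$ of $A$.

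By Theorem~\ref{thm:acyclic} and Lemma~\ref{lem:wall}, there is a standard $C$ such that the $P$-module $L=\bigoplus_a \tilde{M}_{(a,C\tau)}$ has $\Tor_1(L)_n=0$ for all infinite $n$, and hence for all large $n$. The module $L$ is finitely generated, by Gordan's lemma, so each $\Tor_1(L)_n$ has finite length. Thus $L$ is finitely presented. Now $L$ is a submodule of $M$ that contains $\fa^m M$ for some $m$. The quotient $M/L$ has smaller support, so it is finitely presented as well. Hence $M$ is finitely presented.

It follows that all graded submodules of a finitely generated free $P$-module are finitely generated. The same then holds for arbitrary submodules, by passing to leading forms. Every finitely generated tca is a quotient of some $P$, so this proves the theorem over $\bC$. Finally, $P$ and its free modules are defined over $\mathbf{Q}$. An infinite strictly ascending chain of finitely generated submodules, over any field of characteristic~0, is defined over a countable subfield. Such a field embeds in $\bC$, so there is no such chain. \qed

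\end{document}
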